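\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\qb}{\overline{q}}
\newcommand{\ub}{\overline{u}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\step}[1]{\paragraph{\textmd{\emph{#1}}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Global regularity and finite time blow-up for some quasilinear
hyperbolic systems with a strong dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the system $u_{tt}+2\delta(-\Delta)^{\sigma}u_t=\dv S(\nabla u)$ in
$\re^n$, and we ask whether the dissipation keeps smooth solutions smooth.

Our main result is that the Kelvin--Voigt dissipation ($\sigma=1$) fails to do
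so in dimension three, even for the uniformly convex stored energy
$(1+|\nabla u|^2)^{p/2}$. For every large even $p$ we find smooth compactly
supported data, with arbitrarily small energy, for which $\nabla u$ becomes
unbounded in finite time. There is no external force. The singularity is
modelled on an exact self-similar implosion in which inertia, viscosity and
elasticity have the same order.

For the same energies, all smooth solutions are global when
$\sigma\geq\max\{1,n/2\}$. Hence three is the first dimension in which the
Kelvin--Voigt dissipation allows singularities.

\medskip
\noindent\textbf{Mathematics Subject Classification 2020 (MSC2020):}
35L72, 35B44, 35C06, 74D10.
\end{abstract}

\section{Introduction}

Let $n$ be a positive integer. Given an $n\times n$ matrix $F$, we write $|F|$
for its Euclidean norm. Let $A=-\Delta$, regarded as a nonnegative self-adjoint
operator on $L^2(\re^n,\re^n)$, and let $S$ be a map from matrices to matrices.

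We study the quasilinear system
\begin{equation}\label{eqn}
u_{tt}+2\delta A^{\sigma}u_t-\dv S(\nabla u)=0,\qquad t\geq0,
\end{equation}
where $\delta>0$ and $\sigma\geq0$, with initial data
\begin{equation}\label{data}
u(0)=u_0,\qquad u_t(0)=u_1.
\end{equation}
The model case is
\begin{equation}\label{model}
S=W',\qquad W(F)=\frac1p\,(1+|F|^2)^{p/2},\qquad p\geq2.
\end{equation}
Well-known examples of \eqref{eqn} are
\begin{gather}
u_{tt}+2\delta(-\Delta)^{\sigma}u_t-\Delta u=0\qquad(S(F)=F),\label{linear}\\
u_{tt}-u_{xxt}-S(u_x)_x=0\qquad(n=1,\ \sigma=1),\nonumber\\
u_{tt}-\Delta u_t-\dv\left(|\nabla u|^{p-2}\nabla u\right)=0
\qquad(S(F)=|F|^{p-2}F,\ \sigma=1).\label{plap}
\end{gather}
For $\sigma=1$, system \eqref{eqn} is the standard model of a viscoelastic
solid of Kelvin--Voigt type.

The smoothing effects in the linear case \eqref{linear} were determined for all
$\sigma\geq0$ by Ghisi, Gobbino and Haraux~\cite{GGH}, who proposed their
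results as a term of comparison for nonlinear equations. Ghisi and
Gobbino~\cite{GG} then proved global existence for the nonlocal Kirchhoff
equation when $\sigma>1/2$, for arbitrary data of finite energy. They also
raised the issue of how much regularity a strong dissipation gives to
quasilinear hyperbolic equations.

For local nonlinearities and $\sigma=1$, this issue has been studied since the
1960s. In dimension one the dissipation prevents shocks, and smooth solutions
are global~\cite{GMM,Dafermos,Andrews}. In dimension two, global regularity for
large data was proved under growth restrictions in~\cite{Pecher,Engler,KLST}.
In higher dimension there are global weak solutions~\cite{Tsutsumi,FD,KLST},
global smooth solutions for small data~\cite{KS}, and global strong solutions
when $S$ is globally Lipschitz continuous~\cite{Rybka}. For the scalar equation
in dimension three, Kalantarov and Zelik~\cite{KZ} proved uniqueness and $H^2$
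regularity when the energy has growth $p<6$. To our knowledge, it was not known
whether a smooth solution can become singular when $W$ is smooth, convex and
superquadratic.

In this paper we answer that question. For the model \eqref{model}, with $p$
even, the picture is the following.
\begin{itemize}
\item If $\sigma\geq\max\{1,n/2\}$, all smooth solutions are global
(Theorem~\ref{thm:global}). This covers $\sigma=1$ in dimensions one and two.
\item If $\sigma=1$, $n=3$ and $p$ is large, some solutions with smooth
compactly supported data blow up in finite time (Theorem~\ref{thm:blowup}).
\end{itemize}

The first statement is a short complement, based on known energy estimates. The
second one is the main result. The singularity is not caused by a lack of
convexity, nor by the poor regularity of general elliptic systems. Indeed,
solutions to the elliptic and parabolic systems with the same $p$-Laplacian have
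a continuous gradient~\cite{Uhlenbeck,DF}.

The blow-up comes from a smooth backward self-similar solution of \eqref{plap}
(Theorem~\ref{thm:profile}). Informally, a spherical front runs into a weakly
strained core, and leaves behind a material which is almost rigid because $p$
is large. There the radial stress exceeds the hoop stress. This imbalance
allows the front to collapse at the parabolic rate, so that viscosity never
takes over.

The closest phenomena we know occur in gas dynamics. They are the converging
shocks of Guderley~\cite{Guderley}, and the implosions for the compressible
Navier--Stokes equations of Merle, Rapha\"el, Rodnianski and
Szeftel~\cite{MRRS}. In~\cite{MRRS} the profile solves the inviscid equations,
and viscosity is a perturbation. Here viscosity is part of the equation of the
profile, which we solve by a shooting argument in the spirit of Wa\.zewski.

To pass to compactly supported data we use the change of unknowns of
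Pego~\cite{Pego} and Rybka~\cite{Rybka}, which makes the system semilinear. We
then correct finitely many unstable directions, as is customary in blow-up
constructions (see for example~\cite{MRRS}). The use of an intersection of
homogeneous Sobolev spaces for this purpose is borrowed from the literature on
wave maps (see~\cite{Glogic}).

The plan is as follows. Section~\ref{sec:results} contains the statements.
Section~\ref{sec:regular} deals with local existence and global regularity. The
self-similar solution is constructed in Section~\ref{sec:profile}, and the
solutions with compactly supported data in Section~\ref{sec:counter}.

\section{The results}\label{sec:results}

We begin with the notion of solution. Let $H^\infty$ denote the intersection of
all spaces $H^k(\re^n,\re^n)$. Assume that $\sigma\geq1$, that $S$ is a
polynomial map with $S(0)=0$, and that $u_0,u_1\in H^\infty$. Then problem
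\eqref{eqn}--\eqref{data} has a unique maximal solution
$u\in C^\infty([0,T),H^\infty)$, and $T$ can be finite only if $\nabla u$ is
unbounded (see section~\ref{sec:local}). We call $u$ ``the solution'' and $T$
its life span.

\begin{thm}[Global regularity]\label{thm:global}
Let $n\geq1$, let $p\geq2$ be an even integer, and let $S$ be given by
\eqref{model}. Let us assume that $\delta>0$ and $\sigma\geq\max\{1,n/2\}$.

Then, for all $u_0,u_1\in H^\infty$, the solution of
\eqref{eqn}--\eqref{data} is global.
\end{thm}

In the next two results $n=3$ and $\sigma=1$. The substitution
$u(t,x)=2\delta\,\widetilde u(t/2\delta,x/2\delta)$ reduces every $\delta>0$ to
the case $2\delta=1$, without changing $S$. We set
\[
\gamma:=\frac1{p-2},\qquad D:=y\frac{d}{dy}.
\]

\begin{thm}[Self-similar solutions]\label{thm:profile}
There exists $p_0>6$ with the following property. For every real number
$p\geq p_0$ there is a function $a:[0,+\infty)\to(0,+\infty)$, analytic in
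$y^2$, such that the following statements hold true.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Equation)} The function
\begin{equation}\label{ubar}
\ub(t,x):=(-t)^{-\gamma}\,a\!\left(\frac{|x|}{\sqrt{-t}}\right)x
\end{equation}
is a smooth solution of \eqref{plap} in $(-\infty,0)\times\re^3$.
\item \emph{(Behavior at infinity)} The function $y^{2\gamma}a(y)$ has a finite
positive limit as $y\to+\infty$. Moreover, setting $b:=\gamma a+Da/2$, we have
\begin{equation}\label{symbols}
D^ia=O(y^{-2\gamma}),\qquad D^ib=O(y^{-2-2\gamma})\qquad\forall i\geq0.
\end{equation}
\end{enumerate}
\end{thm}

Thus $\nabla\ub(t,0)=a(0)(-t)^{-\gamma}I$ blows up, while $\ub(t,x)$ tends to a
multiple of $|x|^{-2\gamma}x$. This solution has infinite energy. The main
theorem shows that the same singularity arises from compactly supported data,
and that it survives arbitrary polynomial perturbations of lower degree.

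\begin{thm}[Finite time blow-up]\label{thm:blowup}
Let $n=3$, $\sigma=1$ and $2\delta=1$. Let $p\geq p_0$ be an even integer. Let
$S$ be a polynomial map such that $S(0)=0$ and $S(F)-|F|^{p-2}F$ has degree at
most $p-2$, as is the case in \eqref{plap} and in \eqref{model}.

Then for every $\ep>0$ there exist $u_0,u_1\in C_c^\infty(\re^3,\re^3)$ with
the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Small energy)} The data satisfy
$\|u_0\|_{H^2}+\|\nabla u_0\|_{L^p}+\|u_1\|_{L^2}<\ep$.
\item \emph{(Finite life span)} The solution of \eqref{eqn}--\eqref{data} has
life span $T<\ep$.
\item \emph{(Blow-up profile)} It turns out that
\begin{equation}\label{limit}
\lim_{t\to T^-}(T-t)^{\gamma}\,
\bigl\|\nabla u(t,\cdot)-\nabla\ub(t-T,\cdot)\bigr\|_{L^\infty}=0.
\end{equation}
In particular, $|\nabla u(t,0)|\to+\infty$ as $t\to T^-$.
\end{enumerate}
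\end{thm}

\begin{rmk}
Equation \eqref{plap} is invariant under
$u\mapsto\rho^{2\gamma-1}u(\rho^2t,\rho x)$. In dimension three this multiplies
the energy by $\rho^{4\gamma-1}$, so that the equation is energy-supercritical
exactly when $p>6$. This explains statement~(1). There is no conflict with the
small data theory, which requires smallness in stronger norms.
\end{rmk}

\begin{rmk}
Theorem~\ref{thm:blowup} also applies to frame-indifferent energies of the
deformation gradient $G=I+\nabla u$. It is enough to take
$S(F)=W'(I+F)-W'(I)$, where $W(G)$ is $|G|^p/p$ plus a polynomial in $|G|^2$,
$|\operatorname{cof}G|^2$ and $\det G$ whose degree in $G$ is less than $p$. We
do not claim that $\det G$ stays positive.
\end{rmk}

\begin{rmk}
We do not compute $p_0$. The proof gives stability of the blow-up only up to
finitely many directions. Our results do not decide the case of a scalar
unknown in dimension three, nor the ranges $\sigma<1$ and $1<\sigma<3/2$.
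\end{rmk}

\section{Proofs in the regular regime}\label{sec:regular}

\subsection{Local solutions}\label{sec:local}

Let $\sigma\geq1$, and let $S$ be a polynomial map of degree $p-1$ with
$S(0)=0$. Let $\Gamma(t)$ be the Fourier multiplier with symbol
\[
\int_0^te^{-2\delta t'|\xi|^{2\sigma}}dt'\leq C(1+t)(1+|\xi|)^{-2\sigma}.
\]
Problem \eqref{eqn}--\eqref{data} is equivalent to
\begin{equation}\label{duhamel}
u(t)=u_0+\Gamma(t)u_1+\int_0^t\Gamma(t-t')\dv S(\nabla u(t'))\,dt'.
\end{equation}
Let $k>n/2$ be an integer. The operator $\Gamma(t)\dv$ maps $H^k$ to $H^{k+1}$,
and $H^k$ is an algebra. Hence \eqref{duhamel} has a unique local solution in
$H^{k+1}$, by the contraction principle. On bounded time intervals, the
standard tame product estimate gives
\begin{equation}\label{tame}
\|u(t)\|_{H^{k+1}}\leq C+C\int_0^t
\bigl(1+\|\nabla u\|_{L^\infty}^{p-2}\bigr)\|u\|_{H^{k+1}}\,dt'.
\end{equation}
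Therefore the solution can be continued, in all these spaces, as long as
$\nabla u$ is bounded. Smoothness in time follows from \eqref{duhamel} and the
equation.

\subsection{Proof of Theorem~\ref{thm:global}}

Let us assume that the life span $T$ is finite. We set $F:=\nabla u$, and we
write $\|\cdot\|$ for the $L^2$ norm. Multiplying \eqref{eqn} by $u_t$ and by
$-\Delta u$, we find
\begin{gather*}
\frac{d}{dt}\left(\frac12\|u_t\|^2+\int(W(F)-W(0))\,dx\right)
+2\delta\|A^{\sigma/2}u_t\|^2=0,\\
\frac{d}{dt}\left(\delta\|A^{\sigma/2}F\|^2-\langle u_t,\Delta u\rangle\right)
+\sum_i\int W''(F)[\partial_iF,\partial_iF]\,dx=\|\nabla u_t\|^2.
\end{gather*}
Since $\sigma\geq1$, we have $\|\nabla f\|^2\leq\|f\|^2+\|A^{\sigma/2}f\|^2$
for every $f$. The first identity bounds $\|u_t\|$, $\|F\|$ and
$\int_0^T\|\nabla u_t\|^2dt$. The second one then gives
\begin{equation}\label{apriori}
\sup_{t<T}\|F(t)\|_{H^\sigma}<+\infty,\qquad
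\int_0^T\!\!\int(1+|F|^2)^{(p-2)/2}|\nabla F|^2\,dx\,dt<+\infty.
\end{equation}
In each of the following three cases we deduce that $F$ is bounded, which is a
contradiction.

\step{Case $\sigma>n/2$.} It is enough to apply the Sobolev embedding.

\step{Case $\sigma=n/2>1$.} Multiplication by an element of $H^{n/2}$ maps
$H^r$ to $H^{r'}$ whenever $0\leq r'<r\leq n/2$. Hence $S(F)$ is bounded in
$H^r$ for every $r<n/2$. By \eqref{duhamel}, $F$ is bounded in
$H^{r+2\sigma-2}$, and this exponent exceeds $n/2$ when $r$ is close to $n/2$.

\step{Case $\sigma=1$ and $n=2$.} Let $g:=(1+|F|^2)^{p/4}-1$. By the energy
identity and \eqref{apriori}, we have $g\in L^2((0,T),H^1)$. The inequality of
Brezis and Gallou\"et~\cite{BG} states that
\[
\|g\|_{L^\infty}^2\leq C\bigl(1+\|g\|_{H^1}^2\bigr)\log\bigl(e+\|g\|_{H^2}\bigr).
\]
Moreover, $\|g\|_{H^2}$ is bounded by a power of $2+\|u\|_{H^3}$. Thus the
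right-hand side $Y(t)$ of \eqref{tame}, with $k=2$, satisfies
$Y'\leq C(1+\|g\|_{H^1}^2)\,Y\log(e+Y)$. It follows that $Y$ is bounded, and so
is $F$.\qed

\section{The self-similar profile}\label{sec:profile}

\subsection{Reduction to ordinary differential equations}

If $u=\phi(r)x$ with $r=|x|$ and $x\in\re^3$, then $\nabla u$ is symmetric with
eigenvalues $\phi+r\phi_r$, $\phi$, $\phi$, and
$\Delta u=(\phi_{rr}+4\phi_r/r)x$. Let us set
\[
b:=\gamma a+\frac{Da}2,\qquad\lambda:=a+Da,\qquad
P:=(\lambda^2+2a^2)^{1/(2\gamma)}.
\]
Then \eqref{ubar} solves \eqref{plap} if and only if
\[
y^2\left(\gamma+1+\frac D2\right)b=D(D+3)b+D(P\lambda)+2P\,Da.
\]
With $J:=(D+3)b+P\lambda-y^2b/2$, this becomes
\begin{equation}\label{abJ}
Da=2(b-\gamma a),\qquad Db=\frac{y^2}2b+J-3b-P\lambda,\qquad
DJ=\gamma y^2b-2P\,Da.
\end{equation}

We look for solutions in terms of $q=b/(\gamma a)$, $m=P/\gamma$ and
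$j=J/(\gamma a)$. More precisely, we study the system
\begin{align}
Dq&=j-zm+\left(\frac{y^2}2-z-2\right)q,\label{q}\\
Dm&=2(v-1)m,\label{m}\\
Dj&=\gamma y^2q-(z-1)(j+2m),\label{j}
\end{align}
where
\begin{equation}\label{zv}
z:=1+2\gamma(q-1),\qquad\omega:=z+\frac2z,\qquad v:=q+\frac{Dq}{\omega}.
\end{equation}
The initial conditions are
\begin{equation}\label{init}
q(0)=1,\qquad m(0)=\kappa,\qquad j(0)=3+\kappa,
\end{equation}
where $\kappa\geq0$ is the shooting parameter. This problem makes sense also
for $\gamma=0$.

Let $\alpha$ be the solution of $D\alpha=(z-1)\alpha$ with $\alpha(0)=1$. If
$\gamma>0$ and $\kappa>0$, we set
\begin{equation}\label{back}
a:=3^{-1/2}(\gamma\kappa)^{\gamma}\alpha,\qquad b:=\gamma qa,\qquad
J:=\gamma ja.
\end{equation}
Then $\lambda=za$ and $D\log P=2(q-1)+2Dq/\omega=D\log m$. Since
$P(0)=\gamma\kappa$, we obtain $P=\gamma m$, and \eqref{abJ} follows. Our goal
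is to find $\kappa>0$ for which $0<v<1$ for all large $y$.

\subsection{Notation and basic identities}

From \eqref{q} and \eqref{zv} we obtain
\begin{equation}\label{h}
j-zm+\frac{y^2}2q=h,\qquad\text{where}\quad h:=\omega v+\frac{2q(z-1)}z.
\end{equation}
Equation \eqref{j} can be written in the two forms
\begin{align}
D(\alpha j)&=\alpha\bigl(\gamma y^2q-2(z-1)m\bigr),\label{alphaj}\\
Dj&=\gamma y^2q^2-(z-1)\bigl(h+(z+2)m\bigr).\label{j2}
\end{align}
We differentiate \eqref{h}, and we use \eqref{m}, \eqref{j2} and
$Dz=2\gamma\omega(v-1)-\omega(z-1)$. The result is
\begin{equation}\label{v}
\omega Dv=\Psi:=y^2\left(\frac\omega2v-\beta q\right)
-2(z+\gamma\omega)(v-1)m-\frac{2(z-1)^2}z\,m-R,
\end{equation}
where
\begin{gather*}
\beta:=\frac\omega2-1-\gamma q,\qquad
R:=(z-1)h+\omega(v-q)\,\partial_qh,\\
\partial_qh=2\gamma\left(1-\frac2{z^2}\right)v+\frac{2(z-1)}z
+\frac{4\gamma q}{z^2}.
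\end{gather*}
We regard $\Psi$ as a function of $(y,q,m,v)$.

We fix a small absolute constant $\eta>0$, and we always work in the region
\[
0\leq\gamma\leq\eta,\qquad q>0,\qquad\gamma q\leq\eta.
\]
The symbols $O(\eta)$ and $O(\gamma)$ involve only absolute constants. In this
region
\[
|z-1|\leq2\eta,\qquad\omega=3+O(\eta)\in[5/2,4],\qquad\beta=1/2+O(\eta),
\]
and the derivatives of $z$, $\omega$, $\beta$ with respect to $q$ are
$O(\gamma)$. If in addition $0\leq v\leq\max\{1,q\}$, then $R=O(\eta)(1+q)$.

\step{Solutions near the origin.} In the variable $w=y^2$, our system has the
form $2w\,dY/dw=f(w,Y,\gamma)$ with $Y=(q,m,j)$. The map $f$ is analytic, and
it vanishes when $w=0$ and $Y$ is given by \eqref{init}. For $\gamma=\kappa=0$
the Jacobian matrix $\partial_Yf$ at this point has eigenvalues $-3$, $0$, $0$.

Consider the power series $\sum_{i\geq1}c_iw^i$, with norm $\sum|c_i|r^i$. For
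small $\gamma$ and $\kappa$, the operator $2w\,d/dw-\partial_Yf$ has an inverse
on this space, bounded independently of $r$. For small $r$, the contraction
principle gives a solution which is analytic in $w$ and depends continuously on
$(\gamma,\kappa)$. This is the classical theorem of Briot and Bouquet.

For $\gamma=\kappa=0$ the solution is $m=0$, $j=3$ and $q=\sum c_iy^{2i}$, with
$c_0=1$ and $(4i+6)c_i=c_{i-1}$. All coefficients are positive, and
$c_1=1/10$. Hence there exists $\kappa_0\in(0,\eta)$ such that, for all
$\gamma$ and $\kappa$ in $[0,\kappa_0]$, the solution exists in $[0,100]$ and
\begin{equation}\label{start}
\frac{dq}{d(y^2)}>0\ \text{ and }\ \gamma q<\eta\ \text{ in }[0,100],\qquad
q(100)>1000.
\end{equation}
From now on $\gamma$ and $\kappa$ belong to $[0,\kappa_0]$.

\subsection{Two lemmas}

We say that the pair $(\gamma,\kappa)$ is \emph{moderate} if $Dq$ has a first
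positive zero $y_0$, and the value $\qb:=q(y_0)$ satisfies $\gamma\qb\leq\eta$.
In this case $y_0>100$ and $\qb>1000$, by \eqref{start}. The first lemma
describes the front, at the end of which $v$ enters the strip $0<v<1$.

\begin{lemma}[Entering the strip]\label{lemma:in}
The following statements hold true.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item Let $(\gamma,\kappa)$ be moderate. Then $D^2q(y_0)<0$, and there exists
$y_1\in(y_0,2y_0)$ such that $v>1$ and $1<q\leq\qb$ in $(0,y_1)$. Moreover
\begin{equation}\label{entry}
v(y_1)=1,\quad Dv(y_1)<0,\quad q(y_1)\geq\frac\qb2,\quad
\frac{y_1^2\qb}{12}\leq m(y_1)\leq2y_1^2\qb.
\end{equation}
\item The pair $(0,\kappa_0)$ is moderate. For every small enough $\gamma>0$
there exists $\kappa_1\in(0,\kappa_0)$ such that $(\gamma,\kappa)$ is moderate
for all $\kappa\in[\kappa_1,\kappa_0]$, and $\gamma\qb=\eta$ when
$\kappa=\kappa_1$.
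\end{enumerate}
\end{lemma}

\begin{proof}
Let us assume that $v\geq1$ and $1\leq q\leq q_*$ in some interval $[0,y]$,
with $\gamma q_*\leq\eta$. In this interval $z\geq1$, $h\geq0$, and $\alpha$ is
nondecreasing. From \eqref{alphaj} and \eqref{h} we deduce that
\begin{equation}\label{upper}
j\leq4+\frac\gamma2y^2q_*,\qquad m\leq4+y^2q_*.
\end{equation}
We plug the second estimate into \eqref{alphaj}. Since $(z-1)\alpha=D\alpha$
and $z-1\leq2\eta$, we obtain
\begin{equation}\label{lower}
j\geq-8-2\eta y^2q_*.
\end{equation}

\emph{Statement (1).} In $[0,y_0]$ we have $v\geq q\geq1$, so that
\eqref{lower} holds with $q_*=\qb$. Since $Dq(y_0)=0$, equation \eqref{q} gives
\[
z\,m(y_0)\geq\left(\frac12-2\eta\right)y_0^2\qb-8-4\qb,
\qquad\text{hence}\qquad m(y_0)\geq\frac{y_0^2\qb}3.
\]
We follow the solution beyond $y_0$ as long as $1\leq v\leq q$, $q\geq\qb/2$
and $y\leq2y_0$. There $q$ is nonincreasing and $m$ is nondecreasing, so that
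$2m\geq y^2\qb/6\geq\omega y^2/2$. Thus \eqref{v} yields
\[
\omega Dv\leq y^2\left(\frac\omega2-\beta q\right)
+(v-1)\left(\frac\omega2y^2-2m\right)+O(\eta)q\leq-\frac{y^2q}4,
\]
and therefore $Dv\leq-y_0^2\qb/32$.

Whenever $v=q$ we have $D(v-q)=Dv<0$. This shows that $D^2q(y_0)<0$, and that
$v<q$ after $y_0$. Since $v(y_0)=\qb$, the present phase can last only while
$\log(y/y_0)\leq32/y_0^2<1/100$. Recalling that $Dq\geq-4q$, we see that the
thresholds $q=\qb/2$ and $y=2y_0$ are not reached. Hence the phase ends at a
point $y_1$ where $v=1$. The bounds on $m(y_1)$ follow from
$m(y_1)\geq m(y_0)$ and \eqref{upper}.

\emph{Statement (2).} We claim that, if $(\gamma,\kappa)\neq(0,0)$ is not
moderate, then
\begin{equation}\label{escape}
\text{there is $y$ such that $Dq>0$ in $(0,y]$ and $\gamma q(y)>\eta$.}
\end{equation}
Suppose that $Dq>0$ and $\gamma q\leq\eta$ in $(0,y]$, with $y\geq100$. If
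$\kappa>0$, we integrate $D\log m=2(q-1)+2Dq/\omega$. By \eqref{start} and
\eqref{upper} we get
\[
\kappa\left(\frac y{100}\right)^4e^{(q(y)-1)/2}\leq m(y)\leq2y^2q(y).
\]
This bounds both $y$ and $q(y)$. Then $m$ and $j$ are bounded as well, by
\eqref{upper} and \eqref{lower}. Thus the solution reaches either a zero of
$Dq$ or the level $\gamma q=\eta$, and the claim follows. In particular
$(0,\kappa_0)$ is moderate.

If $\kappa=0$ and $\gamma>0$, then $m=0$, and $j>0$ by \eqref{alphaj}. Hence
$Dq\geq y^2q/4$ for $y\geq100$, as long as $\gamma q\leq\eta$. So
\eqref{escape} holds in this case too, and $(\gamma,0)$ is not moderate.

Condition \eqref{escape} is open. Thus, for fixed $\gamma>0$, the moderate
values of $\kappa$ form a closed set which does not contain $0$. On the other
hand $D^2q(y_0)<0$, so that near a moderate pair $y_0$ and $\qb$ are defined
and continuous. Hence every moderate pair with $\gamma\qb<\eta$ is interior to
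the set of moderate pairs. This applies to $(0,\kappa_0)$, and then to
$(\gamma,\kappa_0)$ for small $\gamma$. We define $\kappa_1$ as the smallest
number such that all values in $[\kappa_1,\kappa_0]$ are moderate.
\end{proof}

For a moderate pair, let $(y_1,y_2)$ be the maximal interval in which $0<v<1$.
Since $Dq=\omega(v-q)$, in this interval we have
\begin{equation}\label{strip}
q(y_1)\left(\frac{y_1}y\right)^4\leq q\leq\qb,\qquad
m(y_1)\left(\frac{y_1}y\right)^2\leq m\leq m(y_1),\qquad
\gamma m\leq2\eta y^2.
\end{equation}
By \eqref{h}, $j$ is bounded on bounded intervals, so that the solution cannot
cease to exist inside the strip. There are three possibilities:
$y_2<+\infty$ and $v(y_2)=0$ (\emph{lower exit}), $y_2<+\infty$ and $v(y_2)=1$
(\emph{upper exit}), or $y_2=+\infty$ (\emph{trapped solution}).

\begin{lemma}[Leaving the strip]\label{lemma:out}
Let $(\gamma,\kappa)$ be moderate.
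\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item At a lower exit, $Dv(y_2)<0$.
\item At an upper exit, $Dv(y_2)>0$ and $q(y_2)<4$.
\item For a trapped solution, $j$, $y^2q$ and $y^2m$ are bounded, and
$y^{2\gamma}\alpha$ has a finite positive limit as $y\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point where $Dv=0$, equation \eqref{v} gives $\Psi=0$ and
\[
\omega D^2v=y\,\partial_y\Psi+\partial_q\Psi\,Dq+\partial_m\Psi\,Dm.
\]

\emph{Statement (1).} For $v=0$ we have $\Psi=c\,m-(\beta y^2+r)q$, where
\[
c:=2(z+\gamma\omega)-\frac{2(z-1)^2}z,\qquad
r:=\frac{2(z-1)^2}z-\omega\left(\frac{2(z-1)}z+\frac{4\gamma q}{z^2}\right).
\]
The quantities $c-2$, $r$, $q\,\partial_qc$, $q\,\partial_qr$ and
$q\,\partial_q\beta$ are all $O(\eta)$. If $Dv(y_2)=0$, then
$m=(1/4+O(\eta))y^2q$ at $y_2$. Since there $Dq=-\omega q$ and $Dm=-2m$, we
find
\[
\omega D^2v=(-4+O(\eta))m+\left(\frac12+O(\eta)\right)y^2q
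=\left(-\frac12+O(\eta)\right)y^2q<0.
\]
This is impossible, because $v>0$ on the left of $y_2$.

\emph{Statement (2).} By the last estimate in \eqref{strip}, we have
$(z-1)^2m=O(\eta)(1+q)y^2$. Hence for $v=1$ we obtain
\[
\Psi=y^2\left(\frac{3-q}2+O(\eta)(1+q)\right).
\]
At an upper exit $\Psi\geq0$, and therefore $q<4$. If $Dv(y_2)=0$, then
$q=3+O(\eta)$. In this case
\[
y\,\partial_y\Psi=O(\eta)y^2,\qquad
\partial_q\Psi=\left(-\frac12+O(\eta)\right)y^2,\qquad
Dq=-6+O(\eta),\qquad Dm=0.
\]
It follows that $\omega D^2v=(3+O(\eta))y^2>0$. This is impossible, because
$v<1$ on the left of $y_2$.

\emph{Statement (3).} Here constants may depend on the solution. The functions
$q$, $m$, $v$ are bounded, and \eqref{j2} gives
\begin{equation}\label{jlow}
Dj\geq-C(q+m+v).
\end{equation}
Thus $j\geq-C\log y$, and \eqref{h} implies that $y^2q\leq C\log y$. So $q$ is
integrable at infinity with respect to $dy/y$. The same is true for $v$,
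because $\omega v=\omega q+Dq$. From \eqref{m} we deduce that $y^2m$ is
bounded.

Now the right-hand side of \eqref{jlow} is integrable, so that $j$ is bounded
from below. By \eqref{h} again, $y^2q$ and $j$ are bounded. Finally,
$D\log(y^{2\gamma}\alpha)=2\gamma q$ is integrable at infinity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:profile}}

By Lemmas~\ref{lemma:in} and~\ref{lemma:out}, the crossings at $y_0$, $y_1$ and
$y_2$ are transversal. Therefore each of the two types of exit is an open
condition among moderate pairs. We show that, for every small enough
$\gamma>0$, both types occur in $[\kappa_1,\kappa_0]$.

\step{Upper exit for $\kappa=\kappa_0$.} Let us first take $\gamma=0$. Then
$z=1$, $j\equiv3+\kappa_0$ and $h=3v$. At a point where $v=0$, from \eqref{v}
and \eqref{h} we obtain
\[
3Dv=2m-\frac{y^2}2q=m+j>0.
\]
Hence there is no lower exit. Inside the strip, \eqref{h} gives
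$m=j+y^2q/2-3v>\kappa_0$. By statement~(3) of Lemma~\ref{lemma:out}, the
solution is not trapped. Thus $(0,\kappa_0)$ has an upper exit, and the same is
true for $(\gamma,\kappa_0)$ when $\gamma$ is small.

\step{Lower exit for $\kappa=\kappa_1$.} Now $\qb=\eta/\gamma$. Let
$c_*:=(\log2)/768$, and let us fix $N\geq2$ such that
$c_*\eta N^{-2\eta}\geq N^{-1/2}$. By \eqref{entry} and \eqref{strip}, when
$\gamma$ is small we have
\[
q\geq\frac{\qb}{2N^4}\geq4\qquad\text{for }y_1\leq y\leq\min\{y_2,Ny_1\}.
\]
Hence no upper exit can occur in this range, and it is enough to prove that
$y_2\leq Ny_1$.

Let us assume the contrary. Then $1\leq z\leq1+2\eta$ in $[0,Ny_1]$, so that
$\alpha$ is nondecreasing and $\alpha(Ny_1)\leq N^{2\eta}\alpha(y_1)$. In
$[y_1,2y_1]$ we have $q\geq\qb/32$, hence $z-1\geq\eta/32$, and also
$m\geq y_1^2\qb/48$. We integrate \eqref{alphaj} over $[0,Ny_1]$, and we retain
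the negative term only in $[y_1,2y_1]$. We obtain
\[
j(Ny_1)\leq4+\frac\gamma2N^2y_1^2\qb-c_*\eta N^{-2\eta}y_1^2\qb.
\]

On the other hand, $D(q-1)\leq-\frac52(q-1)$ in $[y_1,Ny_1]$, and \eqref{h}
shows that $j\geq-y^2q/2$ there. Therefore
\[
j(Ny_1)\geq-\frac12N^2y_1^2\left(1+\qb N^{-5/2}\right).
\]
Comparing the two estimates and dividing by $y_1^2\qb$, we arrive at
\[
\frac1{2\sqrt N}\leq\frac4\qb+\frac{\gamma N^2}2+\frac{N^2}{2\qb}.
\]
Since $\qb=\eta/\gamma$, this is false for small $\gamma$.

\step{Conclusion.} The interval $[\kappa_1,\kappa_0]$ is connected, so it is
not the union of two disjoint nonempty open subsets. Hence, for every small
enough $\gamma>0$, some $\kappa\in(\kappa_1,\kappa_0)$ gives a trapped
solution. Through \eqref{back} we obtain a global solution of \eqref{abJ}, with
$a$ positive and analytic in $y^2$. By Lemma~\ref{lemma:out}, the function
$y^{2\gamma}a$ has a finite positive limit, and
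\[
b=O(y^{-2-2\gamma}),\qquad J=O(y^{-2\gamma}).
\]

It remains to prove \eqref{symbols}. If $f$ has at most polynomial growth and
$Df=y^2f/2+g$ with $g=O(y^{-2\gamma})$, then
\begin{equation}\label{gauss}
f(y)=-\int_y^{\infty}e^{(y^2-\rho^2)/4}g(\rho)\,\frac{d\rho}\rho
=O(y^{-2-2\gamma}).
\end{equation}
Let us assume by induction that $D^la$ and $D^lJ$ are $O(y^{-2\gamma})$, and
that $D^lb=O(y^{-2-2\gamma})$, for all $l\leq i$. The terms $P\lambda$ and
$P\,Da$ are homogeneous functions of $(a,b)$ of degree $p-1$, smooth outside
the origin. Thus \eqref{abJ} shows that $D^{i+1}a$, $D^{i+1}b$ and $D^{i+1}J$
are $O(y^{-2\gamma})$. Applying $D^{i+1}$ to the second equation in
\eqref{abJ}, we see that \eqref{gauss} holds for $f=D^{i+1}b$. This completes
the induction.\qed

\section{Counterexamples to global regularity}\label{sec:counter}

In this section $p$ and $S$ are as in Theorem~\ref{thm:blowup}. We set
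\[
S_\mu(F):=\mu^{p-1}S(F/\mu).
\]
This is a polynomial in $(\mu,F)$, with $S_\mu(0)=0$, $S_1=S$ and
$S_0(F)=|F|^{p-2}F$.

\subsection{A semilinear formulation}

Let $s:=3/2-\gamma$, and let $k\geq3$ be an integer to be chosen later. Let $X$
be the Hilbert space of real functions on $\re^3$ whose Fourier transform is a
function such that
\[
\|f\|_X^2:=\|f\|_{\dot H^s}^2+\|f\|_{\dot H^k}^2<+\infty.
\]
Since $s<3/2<k$, we have $\|\widehat f\|_{L^1}\leq C\|f\|_X$. It follows that
$X$ embeds in $L^\infty$, and that $X$ is an algebra. Test functions are dense
in $X$.

Let $\Q:=\nabla\Delta^{-1}\dv$ be the orthogonal projection onto gradients,
acting on the rows of matrix fields. Let $\mathcal X$ be the space of pairs
$Z=(\Phi,K)$ of matrix fields with entries in $X$ such that $\Q\Phi=\Phi$ and
$\Q K=K$. The subspace
\[
\mathcal D:=\left\{(\nabla\psi_1,\nabla\psi_2):
\psi_1,\psi_2\in C_c^\infty(\re^3,\re^3)\right\}
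\]
is dense in $\mathcal X$. Indeed, a field in the range of $\Q$ can be
approximated, on the Fourier side, by gradients of Schwartz functions, and
these functions can then be truncated.

Following~\cite{Pego,Rybka}, we associate with a solution $u$ of
$u_{tt}-\Delta u_t=\dv S_\mu(\nabla u)$ the pair
\begin{equation}\label{pego}
\Phi:=\nabla\Delta^{-1}u_t,\qquad K:=\nabla u-\Phi.
\end{equation}
Since $\nabla u_t=\Delta\Phi$, this pair solves
\begin{equation}\label{semi}
\Phi_t=\Delta\Phi+\Q S_\mu(\Phi+K),\qquad K_t=-\Q S_\mu(\Phi+K).
\end{equation}
The linear part of \eqref{semi} generates a strongly continuous semigroup in
$\mathcal X$, which is contractive both in $\dot H^s$ and in $\dot H^k$. The
nonlinear part is a continuous polynomial on $\mathcal X$. Hence mild solutions
exist locally, are unique, and depend smoothly on the initial datum and on
$\mu$.

If $Z$ solves \eqref{semi} with parameter $\mu$, and $\rho>0$, then
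\begin{equation}\label{scaling}
Z^\rho(t,x):=\rho^{2\gamma}Z(\rho^2t,\rho x)
\quad\text{solves \eqref{semi} with parameter }\rho^{2\gamma}\mu.
\end{equation}

\step{The self-similar solution belongs to $\mathcal X$.} Let $d>0$, and let
$f$ satisfy $|\partial^\nu f|\leq C_\nu(1+|x|)^{-d-|\nu|}$ for all $\nu$. In a
smooth dyadic decomposition, the piece of $f$ which lives where $|x|\sim2^i$
has $\dot H^r$ norm $O(2^{i(3/2-d-r)})$. Hence $f\in\dot H^r$ for every
$r\geq0$ with $r>3/2-d$.

By \eqref{symbols}, this applies to $\nabla\ub(-1)$ with $d=2\gamma$, and to
$\ub_t(-1,x)=b(|x|)x$ with $d=1+2\gamma$. Thus, for every choice of $k$, we
have $\nabla\ub(t)\in X$ and $\ub_t(t)\in\dot H^{s-1}\cap\dot H^{k-1}$, with
continuous dependence on $t<0$. Formula \eqref{pego} then defines a solution
$\overline Z\in C^0((-\infty,0),\mathcal X)$ of \eqref{semi} with $\mu=0$,
which is invariant under the scaling. We set $Z_*:=\overline Z(-1)$.

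\subsection{A basic lemma}

Given $(Z_0,\mu)$ close to $(Z_*,0)$, let $Z$ be the solution of \eqref{semi}
in $[-1,-1/4]$ with $Z(-1)=Z_0$. We define
\[
\mathcal T(Z_0,\mu)(x):=2^{-2\gamma}Z(-1/4,x/2).
\]
The map $\mathcal T$ is smooth with values in $\mathcal X$, and
$\mathcal T(Z_*,0)=Z_*$. Let $L$ be its differential with respect to $Z_0$ at
$(Z_*,0)$.

\begin{lemma}\label{lemma:ess}
If $k$ is large enough, the spectrum of $L$ outside the closed disk of radius
$2^{-\gamma}$ consists of isolated eigenvalues of finite algebraic
multiplicity.
\end{lemma}

\begin{proof}
The linearized system is \eqref{semi} with $S_\mu(\Phi+K)$ replaced by
$B(t)(\Phi+K)$, where $B(t):=S_0'(\nabla\ub(t))$ has entries in $X$. Let $M$ be
the supremum of the operator norm of $B(t,x)$ in $[-1,-1/4]\times\re^3$. This
number does not depend on $k$, and we choose $k$ so that
$2^{3/2-k}e^{2M}\leq1$.

We first claim that, if $F_l\rightharpoonup0$ in $X$, then for each fixed $t$
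\begin{equation}\label{compact}
\|B(t)F_l\|_{\dot H^s}\to0,\qquad
\|B(t)F_l\|_{\dot H^k}\leq M\|F_l\|_{\dot H^k}+o(1).
\end{equation}
By density, the algebra property and the embedding in $L^\infty$, it is enough
to prove this when $B(t)$ is a test function, with $M$ equal to its supremum.
By Rellich's theorem, $F_l\to0$ in $H^{k-1}_{\mathrm{loc}}$. Hence
$B(t)F_l\to0$ in $H^{k-1}$, and $\nabla^k(B(t)F_l)-B(t)\nabla^kF_l\to0$ in
$L^2$. This proves the claim.

Now let $\zeta_l\rightharpoonup0$ be a sequence in the unit ball of
$\mathcal X$, and let $Z_l$ solve the linearized system with
$Z_l(-1)=\zeta_l$. Then $Z_l(t)$ is uniformly bounded, and it tends weakly to
$0$ for every $t$. We apply \eqref{compact} in Duhamel's formula. The error
terms are uniformly bounded, so that their time integrals tend to $0$. Using
also Gronwall's lemma, we find
\[
\|Z_l(-1/4)\|_{\dot H^s}\leq\|\zeta_l\|_{\dot H^s}+o(1),\qquad
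\|Z_l(-1/4)\|_{\dot H^k}\leq e^{2M}\|\zeta_l\|_{\dot H^k}+o(1).
\]
The final rescaling multiplies the $\dot H^r$ norm by $2^{3/2-r-2\gamma}$. By
our choice of $s$ and $k$, we conclude that
$\limsup\|L\zeta_l\|\leq2^{-\gamma}$.

Let $\Pi_l$ be orthogonal projections of finite rank which increase to the
identity. Every bounded sequence $(I-\Pi_l)\zeta_l$ tends weakly to $0$, hence
$\limsup\|L(I-\Pi_l)\|\leq2^{-\gamma}$. Thus $L$ is the sum of an operator of
finite rank and an operator whose norm exceeds $2^{-\gamma}$ by as little as we
wish. The conclusion follows from the analytic Fredholm theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:blowup}}

\step{Correction of the unstable directions.} We fix $k$ as in
Lemma~\ref{lemma:ess}, and $\theta\in(2^{-\gamma},1)$ such that $L$ has no
spectrum on the circle of radius $\theta$. Let $\Pi$ be the spectral projection
corresponding to the exterior of this circle. It has finite rank, and
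$\mathcal D$ is dense. Hence there is a finite dimensional subspace
$E\subset\mathcal D$ which is mapped by $\Pi$ isomorphically onto
$\Pi\mathcal X$.

For sequences in $\mathcal X$ we use the norm
$\|(\zeta_i)\|_\theta:=\sup_{i\geq0}\theta^{-i}\|\zeta_i\|$. Given
$\zeta\in\mathcal X$ and $(f_i)$ with finite norm, there is a unique sequence
$(\zeta_i)$ with finite norm such that
\begin{equation}\label{LP}
\zeta_{i+1}=L\zeta_i+f_i,\qquad\zeta_0-\zeta\in E.
\end{equation}
Indeed, necessarily
$\Pi\zeta_i=-\sum_{l\geq i}(L|_{\Pi\mathcal X})^{i-l-1}\Pi f_l$. This
determines $\zeta_0-\zeta\in E$, and then $(I-\Pi)\zeta_i$ is obtained by
forward iteration. These formulas also show that
$\|(\zeta_i)\|_\theta\leq C(\|\zeta\|+\|(f_i)\|_\theta)$.

Let us write $\mathcal T(Z_*+\zeta,\mu)=Z_*+L\zeta+\mathcal R(\zeta,\mu)$. Near
the origin, $\mathcal R$ has a small Lipschitz constant with respect to
$\zeta$, and $\|\mathcal R(0,\mu)\|\leq C|\mu|$. Let $\mu>0$ and
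$\mu_i:=4^{-\gamma i}\mu$, so that $\mu_i\leq\theta^i\mu$. If $\|\zeta\|$ and
$\mu$ are small, the contraction principle provides a small solution of
\eqref{LP} with $f_i=\mathcal R(\zeta_i,\mu_i)$. In other words,
\[
Z_*+\zeta_{i+1}=\mathcal T(Z_*+\zeta_i,\mu_i),\qquad
\|\zeta_i\|\leq C\theta^i.
\]
By density we can fix a small $\zeta$ such that $Z_*+\zeta\in\mathcal D$. Then,
for all small $\mu>0$, the data $Z_*+\zeta_0$ stay in a bounded subset of a
fixed finite dimensional subspace of $\mathcal D$.

\step{A solution which converges to the profile.} Let $Z$ solve \eqref{semi}
with parameter $\mu$ and $Z(-1)=Z_*+\zeta_0$. By \eqref{scaling} and induction,
its rescaling $Z^\rho$ with $\rho=2^{-i}$ exists in $[-1,-1/4]$, has parameter
$\mu_i$, and starts from $Z_*+\zeta_i$. Hence $Z$ exists in $[-1,0)$, and these
rescalings converge to $\overline Z$ in $C^0([-1,-1/4],\mathcal X)$ as
$i\to+\infty$. Since $X$ embeds in $L^\infty$, we obtain
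\begin{equation}\label{conv}
\lim_{t\to0^-}(-t)^\gamma\,\|Z(t)-\overline Z(t)\|_{L^\infty}=0.
\end{equation}

\step{Conclusion.} Let us write $Z(-1)=(\nabla\psi_1,\nabla\psi_2)$, where
$\psi_1$ and $\psi_2$ are test functions. We set $\rho:=\mu^{-1/(2\gamma)}$ and
$T:=\rho^{-2}$. Then $Z^\rho$ solves \eqref{semi} with parameter $1$ in
$[-T,0)$, and it still satisfies \eqref{conv}. We choose the data
\[
u_0(x):=\rho^{2\gamma-1}(\psi_1+\psi_2)(\rho x),\qquad
u_1(x):=\rho^{2\gamma+1}(\Delta\psi_1)(\rho x).
\]
Let $u$ be the solution of \eqref{eqn}--\eqref{data}. Since $u(t)$ and $u_t(t)$
are in $H^\infty$ and $s>1$, formula \eqref{pego} turns $u$ into a solution of
\eqref{semi} in $\mathcal X$, with initial datum $Z^\rho(-T)$. By uniqueness,
it coincides with $Z^\rho(t-T)$ as long as both exist.

It follows that $\nabla u$ cannot become unbounded before time $T$, so that the
life span is at least $T$. Now \eqref{conv} gives \eqref{limit}, and therefore
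the life span is exactly $T$.

Finally, we let $\mu\to0^+$, so that $\rho\to+\infty$ and $T\to0$. The
functions $\psi_1$ and $\psi_2$ remain in a bounded subset of a finite
dimensional space of test functions. Hence
\[
\|u_0\|_{H^2}^2+\|\nabla u_0\|_{L^p}^p+\|u_1\|_{L^2}^2\leq C\rho^{4\gamma-1},
\]
and the right-hand side tends to $0$ because $\gamma<1/4$.\qed

\begin{thebibliography}{99}

\bibitem{Andrews} \textsc{G.~Andrews}; On the existence of solutions to the
equation $u_{tt}=u_{xxt}+\sigma(u_x)_x$. \emph{J.\ Differential Equations}
\textbf{35} (1980), 200--231.

\bibitem{BG} \textsc{H.~Brezis, T.~Gallou\"et}; Nonlinear Schr\"odinger
evolution equations. \emph{Nonlinear Anal.}\ \textbf{4} (1980), 677--681.

\bibitem{Dafermos} \textsc{C.~M.~Dafermos}; The mixed initial-boundary value
problem for the equations of nonlinear one-dimensional viscoelasticity.
\emph{J.\ Differential Equations} \textbf{6} (1969), 71--86.

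\bibitem{DF} \textsc{E.~DiBenedetto, A.~Friedman}; H\"older estimates for
nonlinear degenerate parabolic systems. \emph{J.\ Reine Angew.\ Math.}\
\textbf{357} (1985), 1--22.

\bibitem{Engler} \textsc{H.~Engler}; Global regular solutions for the dynamic
antiplane shear problem in nonlinear viscoelasticity. \emph{Math.\ Z.}\
\textbf{202} (1989), 251--259.

\bibitem{FD} \textsc{G.~Friesecke, G.~Dolzmann}; Implicit time discretization
and global existence for a quasi-linear evolution equation with nonconvex
energy. \emph{SIAM J.\ Math.\ Anal.}\ \textbf{28} (1997), 363--380.

\bibitem{GG} \textsc{M.~Ghisi, M.~Gobbino}; Kirchhoff equations with strong
damping. \emph{J.\ Evol.\ Equ.}\ \textbf{16} (2016), 441--482.
\texttt{arXiv:1408.3908}.

\bibitem{GGH} \textsc{M.~Ghisi, M.~Gobbino, A.~Haraux}; Local and global
smoothing effects for some linear hyperbolic equations with a strong
dissipation. \emph{Trans.\ Amer.\ Math.\ Soc.}\ \textbf{368} (2016),
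2039--2079. \texttt{arXiv:1402.6595}.

\bibitem{Glogic} \textsc{I.~Glogi\'c}; Globally stable blowup profile for
supercritical wave maps in all dimensions. \texttt{arXiv:2207.06952}.

\bibitem{GMM} \textsc{J.~M.~Greenberg, R.~C.~MacCamy, V.~J.~Mizel}; On the
existence, uniqueness, and stability of solutions of the equation
$\sigma'(u_x)u_{xx}+\lambda u_{xtx}=\rho_0u_{tt}$. \emph{J.\ Math.\ Mech.}\
\textbf{17} (1968), 707--728.

\bibitem{Guderley} \textsc{G.~Guderley}; Starke kugelige und zylindrische
Verdichtungsst\"o{\ss}e in der N\"ahe des Kugelmittelpunktes bzw.\ der
Zylinderachse. \emph{Luftfahrtforschung} \textbf{19} (1942), 302--312.

\bibitem{KZ} \textsc{V.~Kalantarov, S.~Zelik}; Finite-dimensional attractors
for the quasi-linear strongly-damped wave equation. \emph{J.\ Differential
Equations} \textbf{247} (2009), 1120--1155.

\bibitem{KS} \textsc{S.~Kawashima, Y.~Shibata}; Global existence and
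exponential stability of small solutions to nonlinear viscoelasticity.
\emph{Comm.\ Math.\ Phys.}\ \textbf{148} (1992), 189--208.

\bibitem{KLST} \textsc{K.~Koumatos, C.~Lattanzio, S.~Spirito, A.~E.~Tzavaras};
Existence and uniqueness for a viscoelastic Kelvin--Voigt model with nonconvex
stored energy. \emph{J.\ Hyperbolic Differ.\ Equ.}\ \textbf{20} (2023),
433--474.

\bibitem{MRRS} \textsc{F.~Merle, P.~Rapha\"el, I.~Rodnianski, J.~Szeftel}; On
the implosion of a compressible fluid I, II. \emph{Ann.\ of Math.\ (2)}
\textbf{196} (2022), 567--778 and 779--889.

\bibitem{Pecher} \textsc{H.~Pecher}; On global regular solutions of third order
partial differential equations. \emph{J.\ Math.\ Anal.\ Appl.}\ \textbf{73}
(1980), 278--299.

\bibitem{Pego} \textsc{R.~L.~Pego}; Phase transitions in one-dimensional
nonlinear viscoelasticity: admissibility and stability. \emph{Arch.\ Rational
Mech.\ Anal.}\ \textbf{97} (1987), 353--394.

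\bibitem{Rybka} \textsc{P.~Rybka}; Dynamical modelling of phase transitions by
means of viscoelasticity in many dimensions. \emph{Proc.\ Roy.\ Soc.\ Edinburgh
Sect.\ A} \textbf{121} (1992), 101--138.

\bibitem{Tsutsumi} \textsc{M.~Tsutsumi}; Some nonlinear evolution equations of
second order. \emph{Proc.\ Japan Acad.}\ \textbf{47} (1971), 950--955.

\bibitem{Uhlenbeck} \textsc{K.~Uhlenbeck}; Regularity for a class of non-linear
elliptic systems. \emph{Acta Math.}\ \textbf{138} (1977), 219--240.

\end{thebibliography}
\end{document}
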